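\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{prevS}{Previous results for simultaneous approximation}
\newtheorem*{prevM}{Previous results for multiplicative approximation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{On multiplicative Diophantine approximation with real frequencies and moving targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gallagher's multiplicative theorem of 1962 has recently been freed from monotonicity and extended to an arbitrary fixed shift. The proofs use greatest common divisors of the denominators. We show that the denominators need not be integers at all. Let $k\ge2$, and let $(a_n)$ be a sequence of positive real numbers with boundedly many terms in each unit interval. For arbitrary $\psi(n)\in[0,1/2]$ and arbitrary shifts $\gamma_n\in\R^k$, the set
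\[
\Big\{x\in\R^k:\prod_{i=1}^k\|a_nx_i-\gamma_{n,i}\|<\psi(n)\text{ infinitely often}\Big\}
\]
has zero or full measure according as $\sum\psi(n)\log^{k-1}(1/\psi(n))$ converges or diverges. We prove the corresponding law for simultaneous approximation, and show that the condition on $(a_n)$ is necessary for both. The proof is elementary and rests on counting cycles in two graphs.
\end{abstract}

\section{Introduction}
\subsection{Background}
Let $a=(a_n)$ be a sequence of positive real numbers tending to infinity (the frequencies). Let $\gamma=(\gamma_n)$ be a sequence in $\R^k$ (the shifts), and let $\psi:\mathbb N\to[0,1/2]$. We study the sets
\begin{align*}
W_k^\times(a,\psi,\gamma)&=\Big\{x\in\R^k:\prod_{i}\|a_nx_i-\gamma_{n,i}\|<\psi(n)\text{ for infinitely many }n\Big\},\\
W_k(a,\psi,\gamma)&=\Big\{x\in\R^k:\max_{i}\|a_nx_i-\gamma_{n,i}\|<\psi(n)\text{ for infinitely many }n\Big\}.
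\end{align*}
By the Borel--Cantelli lemma they are null when the respective series
\[
S_k^\times(\psi)=\sum_n\psi(n)\Big(\log\frac1{\psi(n)}\Big)^{k-1},\qquad S_k(\psi)=\sum_n\psi(n)^k
\]
converge. Terms with $\psi(n)=0$ are read as zero. The basic question is when divergence alone forces full measure. For $k=1$ it does not, even if $a_n=n$ and $\gamma_n=0$, by the example of Duffin and Schaeffer \cite{DS}. In the following two lists $k\ge2$ and $a_n=n$.

\begin{prevS}\leavevmode
\begin{itemize}
\item Gallagher \cite{G65}: divergence suffices when $\gamma_n=0$.
\item Yu \cite{Yu2} for $k\ge3$, and Allen, Hauke-Treuer and Ram\'irez \cite{AHR} for $k=2$: divergence suffices for every constant shift.
\item Hauke and Ram\'irez \cite{HR}: a Duffin--Schaeffer theorem holds for moving shifts when $k\ge3$.
\end{itemize}
\end{prevS}

\begin{prevM}\leavevmode
\begin{itemize}
\item Gallagher \cite{G62}: divergence suffices when $\psi$ is monotonic and $\gamma_n=0$.
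\item Chow and Technau \cite{CT}: the same holds for every constant shift. This proved a conjecture of Beresnevich, Haynes and Velani \cite{BHV}.
\item Yu \cite{Yu}: fibred results hold for non-monotonic $\psi$ under decay and Diophantine conditions. An unfibred statement is proposed in \cite[Conjecture 1.3]{Yu}.
\item Fr\"uhwirth and Hauke \cite{FH}: the homogeneous multiplicative Duffin--Schaeffer conjecture holds.
\item Hauke-Treuer and Ram\'irez \cite{HTR} for $\gamma_n=0$, and Tan and Zhou \cite{TZ} for every constant shift: divergence suffices for arbitrary $\psi$.
\end{itemize}
\end{prevM}

The closest earlier work is \cite{TZ}. In the critical dimension $k=2$ its proof uses arithmetic twice. It sums overlaps by an estimate for GCD sums, and it discards certain centres by means of rational approximations to the fixed shift. The first step needs integer frequencies and the second needs a constant shift. Real frequencies are a classical topic in metric number theory, see \cite{Harman}, but we know of no earlier form of these laws for arbitrary separated real sequences and arbitrary $\psi$.

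\subsection{Results in this paper}
\begin{defn}
The sequence $a$ has \emph{bounded density} if $\sup_{y}\#\{n:a_n\in[y,y+1]\}<\infty$.
\end{defn}

Examples are $n^\theta$ for $\theta\ge1$, $n\log(n+1)$, and every positive sequence of the form $n+O(1)$.

\begin{theorem}[Main Theorem]\label{main}
Let $k\ge2$ and let $a$ have bounded density. For every $\psi$ and every sequence of shifts $\gamma$:
\begin{enumerate}
\item[(i)] $W_k^\times(a,\psi,\gamma)$ is null if $S_k^\times(\psi)<\infty$, and has full measure otherwise;
\item[(ii)] $W_k(a,\psi,\gamma)$ is null if $S_k(\psi)<\infty$, and has full measure otherwise.
\end{enumerate}
\end{theorem}

The one remaining hypothesis on $a$ cannot be weakened.

\begin{theorem}\label{sharp}
Suppose that $a_n\to\infty$ and that $a$ does not have bounded density. Then for every $k\ge2$ there is $\psi$ with $S_k^\times(\psi)=S_k(\psi)=\infty$ for which $W_k^\times(a,\psi,0)$ and $W_k(a,\psi,0)$ are null.
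\end{theorem}

So the two laws hold for exactly the sequences of bounded density. Taking $a_n=n$ and a constant shift gives new proofs of the zero--one laws of \cite{AHR,HTR,TZ}, and hence of \cite[Conjecture 1.3]{Yu}. We also obtain a law for systems of linear forms and a law for Hausdorff measures.

\begin{corollary}\label{forms}
Let $k\ge2$ and $l\ge1$. For $q\in\Z^l\setminus\{0\}$ let $\Psi(q)\in[0,1/2]$ and $\gamma_q\in\R^k$ be arbitrary. The set of real $k\times l$ matrices $X$ such that
\[
\prod_{i=1}^k\|(Xq)_i-\gamma_{q,i}\|<\Psi(q)\quad\text{for infinitely many }q
\]
is null or full according as $\sum_q\Psi(q)\log^{k-1}(1/\Psi(q))$ converges or diverges.
\end{corollary}

\begin{corollary}\label{haus}
Let $k\ge2$, let $0<\sigma<k$, and let $a$ have bounded density. The Hausdorff $\sigma$-measure of $W_k(a,\psi,\gamma)$ is zero or infinite according as $\sum_na_n^{k-\sigma}\psi(n)^\sigma$ converges or diverges.
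\end{corollary}

\begin{remark}
Since $\psi$ is arbitrary, fixed factors $\|a_n\beta-\gamma_n'\|$ can be absorbed into it. Theorem \ref{main} therefore gives an exact criterion on every fibre with at least two free coordinates. It gives no criterion on a prescribed fibre with only one free coordinate, which is the setting of the main theorems of \cite{Yu}. We also do not treat weighted simultaneous approximation with general weights.
\end{remark}

\section{Notation}
\begin{itemize}
\item $\|y\|$ is the distance from $y$ to the integer lattice. For vectors we use the supremum norm $|\cdot|_\infty$.
\item $|A|$ is the Lebesgue measure of a set $A$, and $\chi_A$ is its indicator function.
\item $\tau$ is the divisor function. We use $\tau(u)\ll_\epsilon u^\epsilon$.
\item $\eta=10^{-4}$ throughout.
\item Constants in $\ll$, $\gg$, $\asymp$ and $O(\cdot)$ depend only on $k$, unless indicated otherwise.
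\end{itemize}

\section{Preliminaries}
For finitely many measurable sets $F_n\subset[0,1]^k$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Big(\sum_n|F_n|\Big)^2\le\Big|\bigcup_nF_n\Big|\sum_{n,m}|F_n\cap F_m|.
\end{equation}
We will treat both parts of Theorem \ref{main} together by means of the following notion.

\begin{defn}
Let $P\ge4$. A \emph{target of scale $P$} is the union $D$ of a finite non-empty family of boxes $B=\prod_{i=1}^k(-r_i,r_i)$, with $P^{-1-\eta}\le r_i\le P^{-1}$, such that
\begin{equation}\label{mult}
\int\Big(\sum_B\chi_B\Big)^2\le12^k|D|.
\end{equation}
\end{defn}

Such a target satisfies
\begin{equation}\label{vol}
\sum_B|B|\ll|D|,\qquad P^{-k(1+\eta)}\le|D|\le(2/P)^k.
\end{equation}
A small cube $(-\psi,\psi)^k$ is a target of scale $1/\psi$. In the multiplicative case we cut off the long arms of the hyperbolic cross, as is done in \cite{HTR,TZ}.

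\begin{lemma}\label{cross}
For all sufficiently small $\psi>0$, the set $\{y\in\R^k:\prod|y_i|<\psi\}$ contains a target $D$ with $|D|\asymp\psi\log^{k-1}(1/\psi)$. Its scale tends to infinity as $\psi\to0$.
\end{lemma}

\begin{proof}
Let $L$ be the least integer with $2^{-L}\le\psi$. Take all boxes $B_j=\prod(-2^{-j_i},2^{-j_i})$ with
\[
j\in\Z^k,\qquad \sum_ij_i=L,\qquad |j_i-L/k|\le\frac{\eta L}{3k}.
\]
There are $\asymp L^{k-1}$ of them, and their sides are admissible for $P=2^{(1-\eta/3)L/k}$. The subsets $\{y:2^{-j_i-1}\le|y_i|<2^{-j_i}\text{ for all }i\}$ are disjoint. Hence $|D|\le\sum_j|B_j|\le2^k|D|$, which gives the stated size. Finally,
\[
\sum_{j'}|B_j\cap B_{j'}|=|B_j|\sum_{j'}2^{-\frac12\sum_i|j_i-j_i'|}\le6^k|B_j|,
\]
and \eqref{mult} follows.
\end{proof}

For Corollary \ref{haus} we need the Mass Transference Principle of Beresnevich and Velani \cite{BV}.

\begin{lemma}\label{MTP}
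Let $0<\sigma<k$ and let $B(x_j,r_j)$ be balls in $\R^k$ with $r_j\to0$. If $\limsup B(x_j,r_j^{\sigma/k})$ has full Lebesgue measure, then $\limsup B(x_j,r_j)$ has infinite Hausdorff $\sigma$-measure.
\end{lemma}

\section{Outline of the proofs}
Everything is deduced from one inequality for finite unions.

\begin{proposition}\label{finite}
For each $k\ge2$ there are $P_0,c_0>0$ with the following property. Let $I$ be finite. For $n\in I$ let $\gamma_n\in\R^k$, and let $D_n$ be a target of scale $P_n\ge P_0$ and measure $v_n$. Let $a_n$ be real numbers with
\begin{equation}\label{hyp}
a_n\ge P_n^{2-2\eta},\qquad |a_n-a_m|\ge3\quad(n\ne m).
\end{equation}
Put $E_n=\{x\in[0,1]^k:a_nx-\gamma_n\in D_n+\Z^k\}$. Then
\[
\Big|\bigcup_{n\in I}E_n\Big|\ge c_0\min\Big\{1,\sum_{n\in I}v_n\Big\}.
\]
\end{proposition}

Two sets $E_n,E_m$ are quasi-independent unless $a_n/a_m$ is very close to a fraction $t/s$. In that case their correlation is at most about $(st)^{-k/2}$. This is summable over $s,t$ when $k\ge3$, so the real problem is $k=2$.

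For fractions of large height, we count closed walks and show that few of the possible relations $sa_n\approx ta_m$ can hold. This replaces the GCD sum estimate.

For fractions of small height, the intersection $E_n\cap E_m$ involves only one residue class modulo $t$ of the centres of $E_n$, and we delete that class. With moving shifts, a single $E_n$ could lose about $t$ of its $t^2$ classes for each $t$, which is too much. The main point is that this cannot happen on average over $n$. The shifts cancel around every cycle of length four, and this forces many of the deleted classes to coincide.

Deleting centres is a familiar device, see \cite{DS,G65,AHR,TZ}. Our count of paths is that of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}. The expectation that moving the shifts does no harm on average comes from Rogers' theorem on unions of residue classes, see \cite[Chapter V]{HRoth}, although that theorem is not used.

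\section{Bounding intersections}\label{bound}
Throughout this section we work under the hypotheses of Proposition \ref{finite}, with $P_0$ sufficiently large. Counting periods gives
\begin{equation}\label{size}
2^{-k}v_n\le|E_n|\le2^kv_n.
\end{equation}

\subsection{A single pair}
Call distinct $n,m\in I$ \emph{linked} if there are integers $h,h'$ with
\begin{equation}\label{link}
1\le h\le P_n^{1+\eta},\qquad 1\le h'\le P_m^{1+\eta},\qquad |ha_n-h'a_m|\le1.
\end{equation}
Any two solutions are proportional. Indeed, if $P_n\le P_m$, say, then
\[
|h_1h_2'-h_2h_1'|\,a_m=|h_2(h_1a_n-h_1'a_m)-h_1(h_2a_n-h_2'a_m)|\le2P_n^{1+\eta}<a_m.
\]
So all solutions are multiples of one coprime solution $(s,t)$. We call it the \emph{label} of the ordered pair $(n,m)$, and write
\[
\Delta=|sa_n-ta_m|\le1.
\]
The label of $(m,n)$ is $(t,s)$. By the separation in \eqref{hyp} we have $s\ne t$, and
\begin{equation}\label{unique}
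\text{$m$ is determined by $n$ and the label.}
\end{equation}

\begin{lemma}\label{pair}
If $n\ne m$ are not linked, then $|E_n\cap E_m|\ll v_nv_m$. If they are linked, then
\begin{align}
|E_n\cap E_m|&\ll v_nv_m\min\Big\{\frac1\Delta,\frac{P_n^{1+\eta}}s,\frac{P_m^{1+\eta}}t\Big\}^k,\label{ov1}\\
|E_n\cap E_m|&\ll K^k\frac{\sqrt{v_nv_m}}{(st)^{k/2}},\qquad\text{where } K=\max\Big\{1,\frac s{P_n},\frac t{P_m}\Big\}\le(st)^\eta.\label{ov2}
\end{align}
\end{lemma}

\begin{proof}
Take boxes $B$ of $D_n$ and $B'$ of $D_m$. Let $r,r'$ be their half-sides in the $i$-th coordinate. By the Fej\'er kernel, the indicator of $\{\|y\|<r\}$ is majorised by a non-negative trigonometric polynomial of degree at most $1/r$ with coefficients $O(r)$. Also $\chi_{[0,1]}$ is majorised by
\[
w(x)=\Big(\frac{\sin\pi(x-1/2)}{2(x-1/2)}\Big)^2,
\]
whose Fourier transform is bounded and supported in $[-1,1]$. Multiply the three majorants and integrate. Only terms with $|ha_n-h'a_m|\le1$ survive, and apart from $(0,0)$ these solve \eqref{link} up to sign. Therefore
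\[
|\{x\in[0,1]:\|a_nx-\gamma_{n,i}\|<r,\ \|a_mx-\gamma_{m,i}\|<r'\}|\ll rr'(1+J),
\]
where $J=0$ for unlinked pairs and $J=\min\{1/\Delta,1/(sr),1/(tr')\}$ for linked pairs.

Multiply over the coordinates and sum over $B,B'$ using \eqref{vol}. This proves the first claim. It also proves \eqref{ov1}, since the minimum there is at least $1$.

For \eqref{ov2}, note that $rr'(1+J)\le2K\min\{r/t,r'/s\}$. Writing $g_n=\sum_B\chi_B$ and $g_m=\sum_{B'}\chi_{B'}$, we get
\[
|E_n\cap E_m|\ll K^k\sum_{B,B'}|t^{-1}B\cap s^{-1}B'|=K^k\int g_n(ty)g_m(sy)\,dy.
\]
Now apply Cauchy--Schwarz and \eqref{mult}. The bound on $K$ follows from $s\le P_n^{1+\eta}$ and $t\le P_m^{1+\eta}$.
\end{proof}

For the rest of this section $k=2$.

\begin{lemma}\label{far}
The sum of $|E_n\cap E_m|$ over linked pairs with $P_m\ge P_n^{1+20\eta}$ is $O(\sum_nv_n)$.
\end{lemma}

\begin{proof}
For such a pair, \eqref{vol} gives $\sqrt{v_m/v_n}\ll P_n^{1+\eta}/P_m\le P_m^{-9\eta}$. Also $st\le P_m^3$. So \eqref{ov2} gives
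\[
|E_n\cap E_m|\ll v_nP_m^{-9\eta}(st)^{-1+2\eta}\le v_n(st)^{-1-\eta}.
\]
Sum over $n,s,t$, using \eqref{unique}.
\end{proof}

It remains to study targets of comparable scale. Fix a large $P$ and a set $I'\subset I$ such that
\[
P\le P_n\le P^{1+20\eta}\quad(n\in I'),\qquad V':=\sum_{n\in I'}v_n\le2.
\]
We call $I'$ a \emph{block}. With $N=\#I'$, the bounds \eqref{vol} give
\begin{equation}\label{block}
P^{-2-44\eta}\le v_n\le4P^{-2},\qquad N\le V'P^{2+44\eta}.
\end{equation}
The \emph{height} of a linked pair in $I'$ is
\[
H(n,m)=\max\{s,t,P\Delta\}\le P^{1+22\eta}.
\]

\subsection{Large heights: counting closed walks}
\begin{lemma}\label{large}
The sum of $|E_n\cap E_m|$ over linked pairs in $I'$ of height greater than $P^{1/8}$ is $O(V')$.
\end{lemma}

\begin{proof}
Let $P^{1/8}\le H\le2P^{1+22\eta}$. We claim that
\begin{equation}\label{edges}
\#\{(n,m)\text{ linked in }I':H(n,m)\le H\}\ll NH^2P^{-1/60}.
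\end{equation}
By \eqref{unique}, at most $2NH^{3/2}\le2NH^2P^{-1/16}$ of these pairs have $\min\{s,t\}\le H^{1/2}$. The others form an undirected graph on $I'$. Let $A$ be its adjacency matrix. Along each edge,
\[
\Big|\frac{sa_n}{ta_m}-1\Big|=\frac{\Delta}{ta_m}\le H^{1/2}P^{-3+2\eta}\ll P^{-2.49}.
\]

Consider a closed walk of length $24$ with labels $(s_i,t_i)$, and put $u=\prod s_i$, $u'=\prod t_i$. When we multiply the ratios $sa_n/(ta_m)$ along the walk, the frequencies cancel. Hence
\[
u,u'\le H^{24},\qquad |u-u'|\ll H^{24}P^{-2.49}.
\]
Since $H^{24}\ge P^3$, there are $O(H^{48}P^{-2.49})$ such pairs $(u,u')$. By the divisor bound there are $O(H^{48}P^{-2.48})$ possible sequences of labels. A walk is determined by its starting point and its labels, so \eqref{block} gives
\[
\operatorname{tr}A^{24}\ll NH^{48}P^{-2.48}\ll H^{48}P^{-0.47}.
\]
The average degree is at most the largest eigenvalue of $A$, which is at most $(\operatorname{tr}A^{24})^{1/24}\ll H^2P^{-1/60}$. This proves \eqref{edges}.

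If $H/2<H(n,m)\le H$, then \eqref{ov1} and \eqref{block} give
\[
|E_n\cap E_m|\ll P^{-4}\big(P^{1+22\eta}/H\big)^2=P^{-2+44\eta}H^{-2}.
\]
Summing over dyadic $H$, the total is
\[
\ll NP^{-2+44\eta-1/60}\log P\le V'P^{88\eta-1/60}\log P\ll V'.\qedhere
\]
\end{proof}

\subsection{Small heights: deleting residue classes}
\begin{lemma}\label{small}
There are measurable sets $F_n\subset E_n$, for $n\in I'$, such that $\sum_n|F_n|\ge V'/8$, and such that the sum of $|F_n\cap F_m|$ over linked pairs in $I'$ of height at most $P^{1/8}$ is $O(V')$.
\end{lemma}

\begin{proof}
All pairs in this proof are linked and have height at most $P^{1/8}$. So $s,t\le P^{1/8}$ and $\Delta\le P^{-7/8}$. We order each pair $(n,m)$ so that $s<t$. Let $T_0$ be a large absolute constant, chosen below. Call the pair \emph{bad} if
\[
E_n\cap E_m\ne\emptyset,\qquad t>T_0,\qquad v_n\le t^{1/4}v_m.
\]

\subsubsection*{Step 1: Pairs that are not bad}
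Here \eqref{ov2} holds with $K=1$. By \eqref{unique}, the pairs with $t\le T_0$ contribute $O(T_0^2V')$ to $\sum|E_n\cap E_m|$. Those with $v_m<t^{-1/4}v_n$ contribute
\[
\ll\sum_nv_n\sum_{s<t}\frac1{st^{9/8}}\ll V'.
\]
It is therefore enough to make $F_n\cap F_m$ empty for all bad pairs.

\subsubsection*{Step 2: The deleted sets}
For $x\in E_n$ let $p_n(x)\in\Z^2$ be the unique vector with $|a_nx-\gamma_n-p_n(x)|_\infty<1/P$. If $(n,m)$ is bad and $x\in E_n\cap E_m$, then
\begin{equation}\label{align}
\big|s(p_n(x)+\gamma_n)-t(p_m(x)+\gamma_m)\big|_\infty\le\Delta+\frac{s+t}P\le3P^{-7/8}.
\end{equation}
Thus the integer vector $sp_n(x)-tp_m(x)$ does not depend on $x$. Since $\gcd(s,t)=1$, the class
\[
c(n,m)=p_n(x)\bmod t\ \in(\Z/t\Z)^2
\]
does not depend on $x\in E_n\cap E_m$ either.

For each bad pair, delete from $E_n$ all $x$ with $p_n(x)\equiv c(n,m)\pmod t$. Let $F_n$ be what remains. Then $F_n\cap F_m=\emptyset$ for all bad pairs. Since $t\le a_n$, deleting one class modulo $t$ from $E_n$ removes measure $O(v_n/t^2)$.

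We must count each deleted class only once. Fix $T\ge T_0$. For each triple $(n,t,c)$ with $T<t\le2T$ that arises from a bad pair, select one such pair $(n,m)$. Form a bipartite graph $G$ by joining, for each selected pair with label $(s,t)$, the left vertex $(n,t)$ to the right vertex $(m,s)$. The measure deleted for this range of $t$ is
\begin{equation}\label{cost}
\ll T^{-2}\sum_{\text{edges of }G}v_n.
\end{equation}
By construction, distinct edges at a left vertex carry distinct classes.

\subsubsection*{Step 3: Cycles of length four}
Let $C(n,t;n',t')$ be the number of common neighbours of the left vertices $(n,t)$ and $(n',t')$, which may be equal. We claim that
\begin{equation}\label{codeg}
C(n,t;n',t')\le\min\{2T,\gcd(t,t')^2\}.
\end{equation}
The first bound follows from \eqref{unique}. For the second, attach to each edge the point
\[
z(n,m)=\frac{c(n,m)+\gamma_n}{t}\in\R^2/\Z^2.
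\]
By \eqref{align},
\begin{equation}\label{z}
\|s\,z(n,m)-\gamma_m\|\le3P^{-7/8}/t.
\end{equation}
Let $(m_1,s_1)$ and $(m_2,s_2)$ be common neighbours, and put
\[
d=z(n,m_1)-z(n,m_2),\qquad d'=z(n',m_1)-z(n',m_2).
\]
The shifts $\gamma_n$ and $\gamma_{n'}$ cancel, so $td=t'd'=0$ in $\R^2/\Z^2$. Next apply \eqref{z} to the four edges. The shifts $\gamma_{m_1}$ and $\gamma_{m_2}$ cancel as well. Since $s_1,s_2<\min\{t,t'\}$, we obtain
\[
\|s_1s_2(d-d')\|\le12P^{-7/8}<\frac1{tt'}.
\]
But $s_1s_2(d-d')$ is annihilated by $tt'$, so it is zero. Hence $t's_1s_2d=0$. As $td=0$ and $s_1s_2$ is coprime to $t$, it follows that $\gcd(t,t')d=0$.

Fix $(m_1,s_1)$. There are then at most $\gcd(t,t')^2$ possible values of $d$, and so of $c(n,m_2)$. Distinct edges at $(n,t)$ carry distinct classes, and \eqref{codeg} follows.

\subsubsection*{Step 4: Counting the edges}
If $(n,t)$ and $(n',t')$ have a common neighbour $(m,s)$, then both $a_n/t$ and $a_{n'}/t'$ lie within $P^{-7/8}/T$ of $a_m/s$. So $|a_{n'}-t'a_n/t|<1$, and $n'$ is determined by $n,t,t'$. By \eqref{codeg}, for every left vertex $(n,t)$,
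\[
\sum_{(n',t')}C(n,t;n',t')\le(2T)^{1/2}\sum_{t'\le2T}\gcd(t,t')\le(2T)^{3/2}\tau(t)\ll T^{8/5}.
\]
Write $\sim$ for adjacency. Using $2\sqrt{v_nv_{n'}}\le v_n+v_{n'}$ and the symmetry of $C$,
\[
\sum_{(m,s)}\Big(\sum_{(n,t)\sim(m,s)}\sqrt{v_n}\Big)^2=\sum_{(n,t),(n',t')}\sqrt{v_nv_{n'}}\,C(n,t;n',t')\ll V'T^{13/5}.
\]
Also $\sum_{(m,s)}v_m\le2TV'$. By Cauchy--Schwarz,
\[
\sum_{\text{edges of }G}\sqrt{v_nv_m}\ll V'T^{9/5}.
\]
Every bad pair has $v_n\le(2T)^{1/8}\sqrt{v_nv_m}$. So \eqref{cost} is
\[
\ll V'T^{-2+1/8+9/5}=V'T^{-3/40}.
\]
Sum over $T=2^jT_0$, $j\ge0$. The total deleted measure is $O(V'T_0^{-3/40})$, which is at most $V'/8$ if $T_0$ is large enough. Since $\sum|E_n|\ge V'/4$ by \eqref{size}, the lemma follows.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{sharp}}
\begin{proof}[Proof of Proposition \ref{finite}]
Each $v_n$ is at most $1$. After discarding indices we may therefore assume that $V=\sum_nv_n\le2$, and we must show $|\bigcup E_n|\gg V$. By \eqref{size} and Lemma \ref{pair}, the diagonal and the unlinked pairs contribute $O(V+V^2)=O(V)$ to $\sum_{n,m}|E_n\cap E_m|$.

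If $k\ge3$, then by \eqref{ov2} and \eqref{unique} the linked pairs contribute
\[
\ll\sum_nv_n\sum_{s,t}(st)^{-k(1/2-\eta)}\ll V.
\]
The claim follows from \eqref{CS}.

Let $k=2$. Split $I$ into the blocks
\[
I_j=\{n:(1+20\eta)^j\le\log P_n<(1+20\eta)^{j+1}\}.
\]
Keep only the even $j$ or only the odd $j$, so that at least half of $V$ is retained. In each retained block take the sets $F_n$ of Lemma \ref{small}. Then $\sum|F_n|\ge V/16$.

Linked pairs from different retained blocks are covered by Lemma \ref{far}. Linked pairs within a block are covered by Lemmas \ref{large} and \ref{small}. Hence $\sum_{n,m}|F_n\cap F_m|\ll V$, and \eqref{CS} again gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The subset of $\R^k/\Z^k$ on which $\prod\|y_i\|<\psi$ has measure $O(\psi\log^{k-1}(1/\psi))$. The subset on which $\max\|y_i\|<\psi$ has measure $(2\psi)^k$. As $a_n\to\infty$, both convergence statements follow from the Borel--Cantelli lemma, applied in each bounded cube.

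Suppose that the relevant series diverges, and let $W$ be the corresponding set. Discard the terms with $\psi(n)=0$. Replace $\psi$ by $\min\{\psi,\psi_0\}$ for a small constant $\psi_0>0$. This preserves divergence and can only shrink $W$. Use Lemma \ref{cross} in case (i), and cubes in case (ii). We obtain targets $D_n$ of scales $P_n\ge P_0$ with $\sum v_n=\infty$, such that $x\in W$ whenever $a_nx-\gamma_n\in D_n+\Z^k$ for infinitely many $n$.

Let $Q=x_0+\lambda[0,1]^k$ be any cube. We show that
\begin{equation}\label{dens}
|W\cap Q|\ge c_0|Q|.
\end{equation}
The substitution $x=x_0+\lambda y$ replaces $a_n$ by $\lambda a_n$ and $\gamma_n$ by $\gamma_n-a_nx_0$. Bounded density is preserved, so we may assume $Q=[0,1]^k$.

A sequence of bounded density is a finite union of sequences whose terms are at least $3$ apart. Along one of them $\sum v_n$ diverges. Pass to it, remove any term below $3$, and renumber in increasing order, so that $a_n\ge n$. Then discard the indices with $v_n<n^{-1-\eta}$, whose total measure is finite. For the remaining indices, \eqref{vol} gives
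\[
a_n\ge n\ge v_n^{-1/(1+\eta)}\ge(P_n/2)^{2/(1+\eta)}\ge P_n^{2-2\eta},
\]
as $P_0$ is large. So \eqref{hyp} holds.

Every tail of the sequence contains a finite set with $\sum v_n\ge1$. By Proposition \ref{finite}, the union of the $E_n$ over every tail has measure at least $c_0$. Hence $|\limsup E_n|\ge c_0$, which proves \eqref{dens}. The constant $c_0$ does not depend on $Q$, so $W$ has full measure by the Lebesgue density theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Unit intervals arbitrarily far out contain arbitrarily many terms of $a$. By the pigeonhole principle there are, for $j\ge1$, disjoint finite index sets $I_j$ and numbers $b_j\ge1$ such that
\[
\#I_j\ge2^{kj},\qquad |a_n-b_j|\le2^{-j}\quad(n\in I_j).
\]
Put $\psi=2^{-j}$ on $I_j$, and $\psi=0$ elsewhere. Both series diverge.

Let $x\in[-R,R]^k$, and suppose that $\prod_i\|a_nx_i\|<2^{-j}$ for some $n\in I_j$. Then $\|b_jx_i\|<(R+1)2^{-j/k}$ for some $i$. The set of such $x$ has measure $O_{k,R}(2^{-j/k})$, which is summable in $j$. So $W_k^\times(a,\psi,0)$ is null, and so is its subset $W_k(a,\psi,0)$.
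\end{proof}

\section{Linear forms and Hausdorff measures}
\begin{proof}[Proof of Corollary \ref{forms}]
We work on the torus $(\R/\Z)^{kl}$. For $q\ne0$, the map $X\mapsto Xq$ sends Haar measure to Haar measure on $(\R/\Z)^k$. This gives the convergence case.

Suppose that the series diverges. As above, we may assume that $\Psi$ is small. For each $q$ with $\Psi(q)>0$, choose a target $D_q$ by Lemma \ref{cross}. Keep only those $q$ whose first non-zero coordinate has a fixed sign, chosen to preserve divergence. Write $q=du$ with $u$ primitive and $d\ge1$, and put
\[
V_u=\sum_d|D_{du}|,\qquad G_u=\bigcup_d\{X:dXu-\gamma_{du}\in D_{du}+\Z^k\}.
\]
If some $V_u$ is infinite, apply Theorem \ref{main} to the variable $Xu$.

Otherwise $\sum_u\min\{1,V_u\}=\infty$. Consider any finite subunion of $G_u$. Multiplying all its frequencies $d$ by one large integer leaves its measure unchanged and makes \eqref{hyp} hold. So Proposition \ref{finite} gives $|G_u|\ge c_0\min\{1,V_u\}$.

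Distinct $u,u'$ are not parallel, so $X\mapsto(Xu,Xu')$ is a surjective homomorphism of tori. The sets $G_u$ are therefore pairwise independent. By the Borel--Cantelli lemma for pairwise independent events, almost every $X$ lies in infinitely many of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{haus}]
The set $W_k(a,\psi,\gamma)$ is the limsup of the supremum-norm balls with centres $(p+\gamma_n)/a_n$, $p\in\Z^k$, and radii $\psi(n)/a_n$. For large $n$, a fixed unit cube meets $O(a_n^k)$ of them. This gives the convergence case.

In the divergence case put
\[
\widetilde\psi(n)=\min\big\{1/2,\ a_n(\psi(n)/a_n)^{\sigma/k}\big\}.
\]
Then $S_k(\widetilde\psi)=\infty$, so $W_k(a,\widetilde\psi,\gamma)$ has full measure by Theorem \ref{main}. Lemma \ref{MTP} completes the proof.
\end{proof}

\end{document}
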